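\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}}

\title{Boundedness of Polarized Minimal Fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
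\begin{abstract}
We remove the Calabi--Yau hypothesis from H.~Zhu's boundedness theorem for polarized log Calabi--Yau fibrations. Consider $\eps$-lc fibrations whose log canonical divisor is relatively nef, polarized by a relatively nef and big Weil divisor. We show that their total spaces are bounded once three intersection numbers are bounded above: the degree of the base, a volume on the general fiber, and a height computed over a curve in the base. Semi-ampleness is not assumed, and the coefficients are arbitrary.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\paragraph{Convention.} Varieties are projective and complex unless we say otherwise.

Birkar and Hacon conjectured that a polarized $\eps$-lc Calabi--Yau fibration has bounded total space when its base, its polarized general fiber and the degree of its canonical divisor are bounded. For log Calabi--Yau fibrations with coefficients in a finite rational set, Jiang--Jiao--Zhu \cite{JJZ} obtained this in codimension one, and H.~Zhu \cite[Theorem 1.3]{Zhu} obtained it in full. Both proofs use moduli of polarized Calabi--Yau pairs. We show that the Calabi--Yau condition is unnecessary: relative nefness of the log canonical divisor is enough, provided its degree is measured by a suitable height.

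\begin{defn}
A \emph{polarized minimal fibration} $f:(X,B,\mathbf M),A\to (Z,H)$ is given by
\begin{itemize}
\item a projective generalized pair $(X,B,\mathbf M)$ with real coefficients,
\item a fibration $f:X\to Z$ such that $D:=K_X+B+\mathbf M_X$ is nef over $Z$,
\item a $\Q$-Cartier Weil divisor $A$ on $X$ which is nef and big over $Z$, and
\item a very ample divisor $H\ge 0$ on $Z$.
\end{itemize}
We put $d=\dim X$, $m=\dim Z$ and $n=d-m$. A general fiber is denoted by $F$, and pullbacks of $H$ are again denoted by $H$.
\end{defn}

\begin{defn}
Let $m\geq1$, and let $\mu\in\Q$ be the number for which $\bar A:=A-\mu H$ satisfies $\bar A^{n+1}\cdot H^{m-1}=0$. The \emph{height} of $f$ is the polynomial
\[
h_f(t):=(D+t\bar A)^{n+1}\cdot H^{m-1}.
\]
It does not change when $A$ is twisted by a Cartier divisor from $Z$. For $m=0$ we set $h_f=0$.
\end{defn}

\begin{thm}[Main theorem]\label{main}
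Given $d\in\mathbb N$ and $v,\eps>0$, there is $t_0\in(0,1]$ such that for every rational $t\in(0,t_0]$ and every $r>0$ there is a constant $C$ with the following property. Let $f:(X,B,\mathbf M),A\to(Z,H)$ be a polarized minimal fibration, with $(X,B,\mathbf M)$ generalized $\eps$-lc of dimension $d$, such that
\[
\vol((D+A)|_F)\le v,\qquad H^m\le r,\qquad h_f(t)\le r .
\]
Then $X$ carries a very ample divisor $H_X$ with
\[
(H_X+B+\mathbf M_X+f^*H)\cdot H_X^{d-1}\le C .
\]
In particular, for each $\delta>0$ the couples $(X,\Supp(B^{\ge\delta}+f^*H))$ are log bounded, where $B^{\ge\delta}$ is the part of $B$ with coefficients at least $\delta$.
\end{thm}

If $D\sim_\R f^*N$, then
\[
h_f(t)=(n+1)\,t^n\vol(A|_F)\;N\cdot H^{m-1},
\]
which is at most $(n+1)vr$ when $H-N$ is pseudo-effective. Theorem~\ref{main} therefore contains \cite[Theorem 1.3]{Zhu}. The gain is that $D|_F$ may have any numerical dimension and need not be semi-ample, so neither a canonical bundle formula nor an Iitaka fibration is assumed to exist. Section~\ref{examples} shows that the $\eps$-lc condition, the relative nefness of $D$ and the smallness of $t$ are all needed. We have not been able to decide whether it suffices for $A$ to be nef and big on the generic fiber. That would bound all relative minimal models with a given generic fiber, a problem close to the cone conjecture.

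Several neighbouring results are known. The case $m=0$, for ordinary pairs with coefficients bounded away from zero, is \cite[Theorem 1.5]{BirP}. Fano type fibrations are treated in \cite{BirF}. Jiao \cite{Jiao} has proved a boundedness theorem for minimal modifications with arbitrary coefficients, which concerns the case $n=0$. Our contribution is the range $0<m<d$. Polarized good minimal models are studied in \cite{BirM,Jiang,MZhu}, where $D$ is semi-ample and the base is that of the Iitaka fibration. The Shafarevich type theorems of \cite{KL,She} bound families over an open set on which degenerations are excluded. Our height is modelled on Viehweg's ample line bundle on the moduli space of polarized manifolds \cite{Vie}.

The proof uses no moduli space. Viehweg's fiber product construction first turns the bound on the height into a birational linear system $|L|$ of bounded volume, with $L$ equivalent to a multiple of $A$ on the generic fiber. The vertical difference between the two cannot be bounded, as the divisors $A=-kE$ on a blow-up show. In \cite{JJZ,Zhu} this is handled by finiteness of log canonical models for boundaries that are not big, using the Calabi--Yau condition. We instead bound the singularities of $L$ by a Wronskian argument, and then replace the vertical difference by a small solution of a linear system given by extremal rays. Cartier indices are controlled by local volumes, as in \cite{HQZ}. Small coefficients are handled by an Izumi type inequality, proved in Appendix~\ref{app}. The deepest boundedness result that we import is the following.

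\begin{thm}[{Birkar \cite[Corollary 1.2]{BirP}}]\label{birkar}
Given $n$ and $\eps>0$, there are positive integers $k,k'$ such that $|kK_F+k'A_F|$ is birational for every $\eps$-lc variety $F$ of dimension $n$ and every nef and big Weil divisor $A_F$ on $F$.
\end{thm}

\section{Preliminary Results}
\subsection{Notation and conventions}
\begin{enumerate}
\item A \emph{fibration} is a morphism $f:X\to Z$ of normal varieties with $f_*\cO_X=\cO_Z$. Its generic fiber is $X_\eta$. If $Z$ is a point, then $H=0$. Volumes on a point equal $1$.
\item A \emph{Weil divisor} has integer coefficients and need not be $\Q$-Cartier. Its volume and pseudo-effectivity are tested on a small $\Q$-factorialization. We write $G\preceq G'$ if $G'-G$ is pseudo-effective.
\item A \emph{valuation} is a positive rational multiple of $\ord_E$, for a prime divisor $E$ over $X$. Log discrepancies are written $a(u,X,B)$, or $a(u,X)$ if $B=0$. A \emph{$\Q$-pair} has an effective boundary with rational coefficients. Always $\eps\le1$.
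\item On a variety $Y$ with a chosen very ample divisor $H_Y$, degrees are taken with respect to $H_Y$.
\item The letter $C$ denotes a constant depending only on the data fixed at that point. It may change from line to line.
\end{enumerate}
We use the cone theorem with the length bound $2d$, and the results of \cite{BCHM}, without further comment.

\subsection{Volumes and linear systems}
\begin{lem}\label{std}
Fix $d$ and $c>0$. Let $Y$ be smooth of dimension $d$ with $H_Y^d\le c$. Let $(X,B)$ be a klt $\Q$-pair of dimension $d$, and let $N$ be a nef $\Q$-divisor on a resolution $p:W\to X$.
\begin{enumerate}
\item If $G\ge0$ on $Y$, then $u(G)\le(\deg G)\,a(u,Y)$ for every valuation $u$. If $G$ is integral, then $|(\deg G)H_Y-G|$ is free. For every pseudo-effective class $y$, the classes $C(\deg y)H_Y\pm y$ are nef.
\item Let $G\geq0$ be a $\Q$-divisor on $Y$, and $P$ a Weil divisor with $P-G$ nef. Then $\cO_Y(K_Y+P+(d+1)H_Y)\otimes\cJ(G)$ is globally generated, and
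\[u(G)-a(u,Y)\le u(\cJ(G))\le u(G).\]
\item If a $\Q$-divisor $G$ on $X$ has $\vol(G)\ge1/c$ and $\vol(G+p_*N)\le c$, then $p_*N\preceq CG$.
\item If the Seshadri constant of $N$ at a very general point exceeds $2d$, and $G$ is a Weil divisor with $G-K_X-p_*N$ big, then $|G|$ is birational.
\item Let $L$ be $\Q$-Cartier on $X$ with $\vol(L)\ge1$. Suppose $u(G)\le c\,a(u,X,B)$ for all $u$ and all $0\le G\sim_\Q L$. Then the local fundamental groups of the smooth locus of $X$ have order at most $(cd)^d$. In particular, $\Q$-Cartier Weil divisors on $X$ have bounded Cartier index.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The multiplicities of $G$ are at most $\deg G$, so $(Y,G/\deg G)$ is lc. Freeness follows by taking cones over $G$. The last claim follows because $K_Y+G/\deg G+2dH_Y$ and $CH_Y-K_Y$ are nef.

(2) This is Nadel vanishing with Castelnuovo--Mumford regularity, together with the definition of $\cJ$ and subadditivity \cite[\S\S9.4--9.5]{Laz}.

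(3) Take a Fujita approximation $P$ of $G$ with $P^d\ge1/(2c)$. Then $dP^{d-1}N\le c$, and Siu's criterion \cite[Theorem 2.2.15]{Laz} shows that $CP-N$ is big.

(4) After blowing up, there is a Weil divisor $G_W\sim_\Q K_W+N+\Delta$ with $p_*G_W\le G$ and $(W,\Delta)$ log smooth and klt. Apply Kawamata--Viehweg vanishing on the blow-up of two very general points.

(5) If $u$ is centered at a closed point, counting sections gives $\sup_Gu(G)\ge\vol(u)^{-1/d}$. So all local volumes of $(X,B)$ are at least $c^{-d}$. By \cite[Corollary 1.4]{XZ}, the order of the group is at most $d^d$ divided by the local volume.
\end{proof}

\begin{lem}\label{morse}
Let $W\to Z$ be a fibration with $W$ smooth and $m,n\geq1$, and let $H$ be very ample on $Z$. Let $N,D$ be semi-ample $\Q$-divisors on $W$ such that $N-D$ is nef on the general fiber. Then for $\lambda\ge1$,
\[
\vol(N-D+\lambda H)\ge\binom dm\lambda^m(N-D)^nH^m-d\lambda^{m-1}D\,(N+H)^{d-1}.
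\]
\end{lem}
\begin{proof}
Suppose $kP$ is free and $T\in|kP|$ is smooth. Summing the restriction sequences to $T$ gives, for every $G$,
\begin{equation}\label{restr}
\vol(G+\lambda P)\le\vol(G)+\frac dk\int_0^\lambda\vol((G+sP)|_T)\,ds .
\end{equation}
Here volumes are added over connected components. Taking $P=D$, we get
\[
\vol(N-D+\lambda H)\ge(N+\lambda H)^d-\frac dk\int_0^1\vol((N-sD+\lambda H)|_T)\,ds .
\]
Let $T_j\subset T$ be cut out by $j$ general members of $|H|$. Applying \eqref{restr} repeatedly with $P=H$ bounds the integrand by
\[
\sum_{j=0}^m\binom{d-1}j\lambda^j\vol((N-sD)|_{T_j}).
\]
For $j<m$ the volume is at most $kDN^{d-1-j}H^j$. For $j=m$ it equals $kD(N-sD)^{n-1}H^m$, because $T_m$ lies in general fibers. After integration and multiplication by $d/k$, the term $j=m$ becomes $\binom dm\lambda^m(N^n-(N-D)^n)H^m$. Since $(N+\lambda H)^d\ge\binom dm\lambda^mN^nH^m$, the lemma follows.
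\end{proof}

\subsection{Bounded sequences and numerical classes}\label{seq}
The Picard number can jump in a bounded family, and our real divisors may involve the additional classes. We deal with this as follows.

Fix a non-principal ultrafilter on $\mathbb N$. Limits and the phrase ``almost all $i$'' refer to it. Let $\K$ be the corresponding ultrapower of $\C$, an algebraically closed field. A sequence of embedded varieties $Y_i$ of bounded degree and dimension is cut out by boundedly many equations of bounded degree, so it defines a variety $Y_\infty$ over $\K$. The same holds for subvarieties and maps. Conversely, a finite diagram over $\K$ spreads out to a family over a complex variety. It yields a sequence of fibers, almost all of which lie over any given dense open set. We call such sequences \emph{bounded}.

Let $(Y_i,H_Y)$ be a bounded sequence of smooth varieties. Give $N^1(Y_i)_\R$ the norm
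\[
\|x\|=\min\{c : cH_Y\pm x\text{ are nef}\},
\]
and give $N_1(Y_i)_\R$ the dual norm. Put $\Lambda=N^1(Y_\infty)_\R$. Fix divisors on $Y_\infty$ forming a basis of $\Lambda$, and rational $1$-cycles forming the dual basis. For almost all $i$ they define an inclusion $\Lambda\subset N^1(Y_i)_\R$ and a projection
\[
\pr:N^1(Y_i)_\R\longrightarrow\Lambda .
\]
Both maps have bounded norm with respect to a fixed norm on $\Lambda$. The classes of a bounded sequence of divisors lie in $\Lambda$ for almost all $i$.

\begin{lem}\label{classes}
\leavevmode
\begin{enumerate}
\item Fix $c>0$ and a positive integer $I$. For almost all $i$, every rational $1$-cycle $\gamma$ on $Y_i$ with $\|\gamma\|\le c$ and homology class in $\frac1IH_2(Y_i,\Z)$ is orthogonal to $\ker\pr$. The restrictions of these $\gamma$ to $\Lambda$ lie in a fixed finite set.
\item If $x_i$ are nef (respectively pseudo-effective) classes of bounded degree, then $\lim\pr(x_i)$ is nef (respectively pseudo-effective) on $Y_\infty$.
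\end{enumerate}
\end{lem}
\begin{proof}
We may assume $d=\dim Y_i\ge2$. Let $\gamma_i$ first be curves of bounded degree. Then $\gamma_\infty$ is numerically equivalent to a combination of the basis cycles. For $1$-cycles this is a rational homological equivalence \cite{Lie}, so it persists on almost all $Y_i$. Hence $x\cdot\gamma_i=\pr(x)\cdot\gamma_\infty$ for all $x$. Applying this to arbitrary curves on $Y_\infty$, and to members of covering families, gives (2) by \cite{BDPP}.

For (1), finiteness is clear, since $\gamma$ takes bounded values in $\frac1I\Z$ on the basis of $\Lambda$. It suffices to prove orthogonality for an arbitrary sequence $\gamma_i$ of such cycles. Almost all $Y_i$ lie in one smooth polarized family. By hard Lefschetz and the theorem on $(1,1)$-classes, $I'\gamma_i\equiv G_i\cdot H_Y^{d-2}$ for a fixed integer $I'>0$ and Weil divisors $G_i$. If $\|G_i\|$ is bounded, then $G_i+CH_Y$ is very ample, and we are back to curves of bounded degree.

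Suppose instead that $\|G_i\|\to\infty$. Put $x=G_i/\|G_i\|$ and $b_j=\lim x^jH_Y^{d-j}$. Since $\|\gamma_i\|\le c$, we have $b_1=b_2=0$. Assume $b_1=\dots=b_k=0$ with $2\le k<d$, and consider the products of nef classes
\[
\Omega=(H_Y\pm x)(H_Y+x)^{k-2}H_Y^{d-k-1}.
\]
The Hodge index inequality $(x^2\Omega)(H_Y^2\Omega)\le(xH_Y\Omega)^2$ gives $\pm b_{k+1}\le0$ in the limit. Thus $b_j=0$ for all $j\geq 1$.

Let $\alpha=2H_Y+x$ and $\beta=2H_Y$, and let $s$ be maximal with $s\beta\preceq\alpha$. Diskant's inequality \cite[Theorem F]{BFJ} reads
\[
\bigl((\alpha^{d-1}\beta)^{\frac1{d-1}}-s(\beta^d)^{\frac1{d-1}}\bigr)^d\le(\alpha^{d-1}\beta)^{\frac d{d-1}}-(\alpha^d)(\beta^d)^{\frac1{d-1}},
\]
where the bracket on the left is nonnegative. The right side tends to $0$, so $s\to1$. Then $x+2(1-s)H_Y$ is pseudo-effective with degree tending to $0$. Lemma~\ref{std}(1) gives $\|x\|\to0$, contradicting $\|x\|=1$.
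\end{proof}

\begin{lem}[Ample models]\label{models}
Let $(W_i,\Delta_i)$ be the bounded sequence given by a log smooth klt $\Q$-pair over $\K$. Let $M_i$ be nef $\R$-divisors of bounded degree on $W_i$. Suppose that $M_i\succeq\theta H_W$ and $K_{W_i}+\Delta_i+M_i\succeq\theta H_W$ for a fixed $\theta>0$. Then, for almost all $i$, the ample models of $K_{W_i}+\Delta_i+M_i$ and the maps to them from $W_i$ are bounded.
\end{lem}
\begin{proof}
By Lemma~\ref{classes}, $M_\infty=\lim\pr(M_i)$ is nef and big, and $K+\Delta+M_\infty$ is big. A neighbourhood of $\Delta+M_\infty$ in $\Lambda$ is therefore represented by a rational polytope of klt boundaries with a fixed ample part. By finiteness of models \cite[Theorem E, Corollary 1.1.5]{BCHM}, there are a sequence of flips and divisorial contractions $\phi:W_\infty\dashrightarrow X^\flat_\infty$ and a contraction $X_\infty^\flat\to X_\infty^c$ that give a minimal model and the ample model of $K+\Delta+\pr(M_i)$ for almost all $i$.

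Each contraction in this diagram admits a klt pair whose anti-log canonical divisor is relatively ample. This persists for almost all $i$. By the cone theorem, the relative cones of curves are then spanned by curves of bounded degree. Such curves lift to curves of bounded degree on a bounded common resolution. By Lemma~\ref{classes}(1), the class $M_i-\pr(M_i)$ descends through each contraction in turn. Thus $\phi_i$ is $(K+\Delta_i+M_i)$-nonpositive, and $D_i^\flat:=\phi_{i*}(K+\Delta_i+M_i)$ is pulled back from $X^c_i$.

Fix an effective ample divisor $H^\flat$ on $X_\infty^\flat$, with strict transform $G_i$ on $W_i$. For a fixed $\theta'>0$ we can write $M_i\equiv\theta'(H_W+G_i)+E_i$, with $E_i\ge0$ of bounded degree. The class $(1-s)M_i+s\theta'H_W$ is ample for $0<s<1$. So for a fixed small $s$, Lemma~\ref{std}(1) provides a klt boundary $\Theta_i\equiv\Delta_i+M_i$ with $\Theta_i\ge s\theta'G_i$. Its pushforward to $X_i^\flat$ is klt.

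Apply the cone theorem to $\phi_{i*}\Theta_i-s\theta'H^\flat$. It shows that every extremal ray on which $D_i^\flat\le0$ contains a curve of $H^\flat$-degree at most $2d/(s\theta')$. A sequence of such curves defines a curve on $X_\infty^\flat$, and we may compute the degree of $D^\flat_i$ there, with $\pr(M_i)$ in place of $M_i$. That degree is positive unless the curve is contracted to $X^c_\infty$. Hence $D_i^\flat$ is nef, and it vanishes exactly on the face contracted to $X^c_i$. By the base point free theorem, $X_i^c$ is the ample model.
\end{proof}

\section{Proof of the Main Theorem}
Until the end of the proof of Theorem~\ref{crit}, pairs are ordinary $\Q$-pairs and $D=K_X+B$.

\subsection{Bounded birational contractions}
\begin{prop}\label{contr}
Fix $d,c,\eps$. Let $(X,B)$ be $\Q$-factorial and $\eps$-lc of dimension $d$, with $D$ nef. Let $L\ge0$ be a Weil divisor with $|L|$ birational and $\vol(D+L)\le c$. Then there are a smooth variety $Y$, a very ample divisor $H_Y$ and a birational contraction $\pi:Y\dashrightarrow X$ such that the following hold for all valuations $u$ and all $q>0$.
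\begin{enumerate}
\item $H_Y^d\le C$ and $D+\pi_*H_Y\preceq CL$. The $\pi$-exceptional divisors and the strict transform of $L$ are supported on a reduced divisor $\Sigma$ of degree at most $C$.
\item $C^{-1}a(u,Y)\le a(u,X,B)\le Ca(u,Y)$.
\item If $\varphi$ is a quotient of nonzero sections of a divisor $G\preceq qL$, then its poles on $Y$ have degree at most $Cq$, and $|u(\varphi)|\le Cq\,a(u,X,B)$.
\item If $G\preceq qL$ is a nef effective $\Q$-divisor, then $u(G)\le Cq\,a(u,X,B)$.
\end{enumerate}
These properties persist, with another $C$, when $Y$ is replaced by a bounded smooth blow-up.
\end{prop}
\begin{proof}
\emph{Step 1: a first bounded model.}
Let $p:W\to X$ be a log resolution on which the mobile part $M$ of $|L|$ is free. Let $\Sigma_W$ be the reduced sum of the exceptional divisors and the components of the strict transform of $L$. By \cite[Lemma 3.2]{HMX},
\[
\Sigma_W\cdot M^{d-1}\le 2^d\vol(K_W+\Sigma_W+(4d+2)M)\le 2^d\vol(K_X+(4d+3)L)\le C .
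\]
Thus the image of $(W,\Sigma_W)$ under $|M|$ is bounded. Let $Y_1$ be a bounded log resolution of it. We may assume that $W$ dominates $Y_1$, and then $p_*H_{Y_1}\preceq CL$. Also $D\preceq CL$ by Lemma~\ref{std}(3).

Let $\varphi$ be as in (3), and let $M_\varphi$ be the free part of its pencil on a resolution. Then
\[
M_\varphi\cdot H_{Y_1}^{d-1}\le q\,(M_\varphi/q+H_{Y_1})^d\le q\vol(CL).
\]
This proves the degree bound in (3) on $Y_1$, and on any bounded blow-up of $Y_1$.

\step{Step 2: log discrepancies.}
Fix a finite set $\mathcal S$ of valuations. Choose general effective $\Q$-divisors $A_0$ and $G\sim_\Q D+A_0$ containing none of their centers, with $A_0\preceq L$ ample and $(X,B+A_0)$ $\frac\eps2$-lc. Let $\omega$ be a rational $q$-canonical form with $\Div_X\omega=q(G-B-A_0)$. In the notation of Appendix~\ref{app}, $\omega$ is $\frac\eps2$-lc, and $a_\omega(u)=a(u,X,B)$ for $u\in\mathcal S$.

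Take general sections $s_0,\dots,s_d$ of $L$, with divisors $L_j$, and put $\omega_1=\bigwedge_jd\log(s_j/s_0)$. Then $\Div_X\omega_1\ge-\sum L_j$. Hence $1$ and $\omega_1^q/\omega$ are sections of $q(G+\sum L_j)\preceq CqL$. By Step 1, the zeros and poles of $\omega$ on $Y_1$ have degree at most $Cq$. Theorem~\ref{izumi} and Lemma~\ref{std}(1) give
\[
C^{-1}a(u,Y_1)\le a_\omega(u)\le Ca(u,Y_1)\qquad\text{for all }u .
\]
As $\mathcal S$ is arbitrary, (2) holds on $Y_1$, and in the same way on any bounded smooth blow-up. The rest of (3) follows from Lemma~\ref{std}(1). For (4), add a small effective ample divisor to $G$, and use (3) to compare the sum with an equivalent divisor not containing the center of $u$.

\step{Step 3: extracting the divisors of $X$.}
Let $\mathcal S$ consist of the divisors on $X$ that are exceptional over $Y_1$. Write $-\frac1q\Div_{Y_1}\omega=\Gamma^+-\Gamma^-$ with $\Gamma^\pm\geq0$ of bounded degree, and set
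\[
b(u)=a(u,Y_1)-\tfrac1k\,u(\cJ(k\Gamma^+))+\tfrac1k\,u(\cJ(k\Gamma^-)).
\]
By Lemma~\ref{std}(2), $|b-a_\omega|\le\frac1ka(\cdot,Y_1)\le\frac\eps8a_\omega$ for a bounded $k$. So $b(E)\ge\eps/4$ for every prime divisor $E$ over $X$, and $b(E)\le1+\eps/8$ for $E\in\mathcal S$.

By Lemma~\ref{std}(1) and (2), both ideals are generated in bounded degree. They therefore have a bounded log resolution $(Y_2,\sum E_j)$, and on it
\[
b(u)=a\bigl(u,Y_2,\textstyle\sum E_j\bigr)+\sum b(E_j)\,u(E_j).
\]
Let $E\in\mathcal S$ be exceptional over $Y_2$. Its center lies in some $E_j$, since otherwise $b(E)\ge2$. Then the nonnegative integer $a(E,Y_2,\sum E_j)$ is less than $1$. So $E$ is toroidal, with weights at most $8/\eps$. A bounded toroidal blow-up $Y\to Y_2$ extracts all such divisors. Take for $\Sigma$ the reduced sum of the transform of $\Sigma_W$ and the divisors exceptional over the image of $|M|$.
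\end{proof}

\begin{lem}[General fibers]\label{fiber}
Given $n,v,\eps$, there are $l_0\in\mathbb N$ and $t_0\in(0,1]$ with the following property. Let $(F,B_F)$ be $\eps$-lc of dimension $n$ with $D_F=K_F+B_F$ nef. Let $A_F$ be a nef and big Weil divisor with $(D_F+A_F)^n\le v$. Then $l_0A_F$ is Cartier, $|l_0A_F|$ is birational, and $(F,B_F+2t_0G)$ is klt for all $0\le G\sim_\Q A_F$.
\end{lem}
\begin{proof}
On a small $\Q$-factorialization, take $L\in|kK_F+k'A_F|$ as in Theorem~\ref{birkar}, and put $N=kD_F+k'A_F$. By Lemma~\ref{std}(3), $L\preceq N\preceq CL$. Proposition~\ref{contr}(4) gives $t_0$. It also lets us apply Lemma~\ref{std}(5) to $N$ on $F$. Thus $A_F$ has bounded Cartier index, and $A_F^n\ge1/C$. Now $K_F+L\preceq CA_F$ by Lemma~\ref{std}(3), and Lemma~\ref{std}(4) gives $l_0$.
\end{proof}

\subsection{From the height to a bounded linear system}
In this subsection $f:(X,B),A\to(Z,H)$ is a polarized minimal fibration such that $(X,B)$ is $\eps$-lc, $D$ is ample, and $\vol((D+A)|_F)\le v$. We take $l_0,t_0$ from Lemma~\ref{fiber} and fix a rational $t\in(0,t_0]$. The next lemma is a form of Viehweg's fiber product argument \cite[Chapter 6]{Vie}.

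\begin{lem}\label{pos}
Assume $m,n\geq1$. Let $l$ be a positive multiple of $l_0$, and let $\mathcal E\subset f_*\cO_X(lA)$ be a subsheaf of rank $\rho>0$. There is a vertical Weil divisor $R$ on $X$ such that
\begin{enumerate}
\item over a big smooth open subset of $Z$, it is the pullback of a divisor of degree at least $\deg\mathcal E$, and
\item the stable base locus of $D+t\bigl(A-\frac1{l\rho}R\bigr)+(m+2)H$ does not meet $X_\eta$.
\end{enumerate}
\end{lem}
\begin{proof}
By flattening, choose a resolution $Z'\to Z$, a log resolution $p:W\to X$ and a morphism $g:W\to Z'$ such that every divisor whose image in $Z'$ has codimension at least two is $p$-exceptional. Let $\Delta$ be the positive part of the crepant pullback of $B$, and put $A_W=\lfloor p^*lA\rfloor$. Let $\mathcal E'\subset g_*\cO_W(A_W)$ be the saturated subsheaf with the same generic fiber as $\mathcal E$. Let $R'$ represent $\det\mathcal E'$, and set $R=p_*g^*R'$. Then (1) holds.

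Let $Z^\circ\subset Z'$ be a big open set over which $g$ is flat and $\mathcal E'$ is locally free. The $\rho$-fold fiber product $W^\rho$ over $Z^\circ$, with projections $p_j$, is integral and Gorenstein. The inclusion $\det\mathcal E'\subset\mathcal E'^{\otimes\rho}$ gives an effective Cartier divisor $G\sim\sum p_j^*A_W-R'$ on $W^\rho$. On the generic fiber, $G$ comes from $X_\eta^\rho$.

The log canonical threshold of an exterior product of complete linear systems is the minimum of the thresholds of the factors \cite[Proposition 8.11]{KP}. So Lemma~\ref{fiber} shows that $(X_\eta^\rho,\sum p_j^*B+\frac tlG)$ is klt. Take a log resolution $\widetilde W$ of a compactification of $W^\rho$ over $Z'$. Let $\widetilde\Theta$ be the closure of the positive part of the crepant pullback of this pair to the generic fiber of $\widetilde W$.

By weak positivity \cite[Theorem 1.1]{Fuj}, the direct image of any sufficiently divisible multiple of $K_{\widetilde W/Z'}+\widetilde\Theta$ is weakly positive. Let $H'$ be a small ample $\Q$-divisor on $Z'$. Since $D+tA$ is ample on $X_\eta$, it follows that for a suitable $k$ the global sections of $k(K_{\widetilde W/Z'}+\widetilde\Theta+\rho H')$ induce a free subsystem of $|k\sum p_j^*(D+tA)|$ on $X_\eta^\rho$.

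The pushforward of $\widetilde\Theta$ is at most $\sum p_j^*\Delta+\frac tlG$, and the conductor of $W^\rho$ is an ideal. So these sections are sections of the line bundle
\[
k\Bigl(\sum p_j^*(K_{W/Z'}+\Delta)+\tfrac tlG+\rho H'\Bigr)
\]
on $W^\rho$. Restrict them to the diagonal. Multiply suitable powers by a nonzero section of the corresponding multiple of the big divisor $K_{Z'}+(m+2)H-H'$. Finally push forward to $X$, on which no divisor lies over $Z'\setminus Z^\circ$. This proves (2).
\end{proof}

\begin{prop}\label{system}
Assume in addition that $H^m\le r$ and $h_f(t)\le r$. Then there are Weil divisors $L\ge0$ and $V$ on $X$ such that $|L|$ is birational, $V$ is vertical, $L+V$ is linearly equivalent to a positive multiple of $A$, and
\[
\vol(D+L)\le C,\qquad\vol((D+L)|_F)\le C .
\]
Here $C$ depends only on $d,v,\eps,t,r$.
\end{prop}
\begin{proof}
If $m=0$, take $L\in|l_0A|$. If $n=0$, take $L=f^*H$. Then $h_f(t)=D\cdot H^{d-1}$, and the Khovanskii--Teissier inequalities bound $(D+H)^d$. Assume now that $m,n\ge1$.

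We will use the following remark twice. Let $N$ be nef on a resolution of $X$ and equal to $D+tA$ on the generic fiber. Then $N+H$ has Seshadri constant at least $t/l_0$ at a very general point. To see this, use $|l_0A_F|$ for curves in a fiber and $|H|$ for all other curves.

\step{Step 1: restriction to a curve.}
Let $S\subset Z$ be a general curve cut out by $m-1$ members of $|H|$. In this step all divisors are restricted to $X_S=f^{-1}(S)$. The pair $(X_S,B)$ is $\eps$-lc, with log canonical divisor $D+(m-1)H$.

Large multiples of a relatively ample divisor over a curve have no cohomology in degree at least two. By continuity,
\[
\vol(\bar A+H)\ge(\bar A+H)^{n+1}\ge l_0^{-n}.
\]
A section of a multiple of $\bar A+H$ gives a rank one subsheaf, to which we apply Lemma~\ref{pos} over $S$. It follows that
\[
N_S:=D+t\bar A+(m+3)H
\]
is nonnegative on horizontal curves. It is ample over $S$, so it is nef. Moreover,
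\[
N_S^{n+1}\le h_f(t)+(n+1)(m+3)rv\le C .
\]
Each of $D$, $H$, $K_{X_S}$ and $\bar A+H$ is $\preceq CN_S$. By Lemma~\ref{std}(3), $N_S\preceq C(\bar A+H)$. The remark above and Lemma~\ref{std}(4) now give a bounded multiple $l$ of $l_0$ such that $lA-\lfloor l(\mu-1)\rfloor H$ has a nonzero section on $X_S$.

\step{Step 2: normalizing $A$.}
The torsion-free sheaf $\mathcal F=f_*\cO_X(lA)$ has rank at most $l^nv+n$, and its formation commutes with restriction to a general $S$. By Step 1, $\mathcal F|_S$ has a subsheaf of slope at least $l\mu H^m-C$. By the Grauert--M\"ulich theorem \cite[Theorem 3.1.2]{HL}, restriction to a general $S$ raises the maximal slope by at most $\operatorname{rank}(\mathcal F)H^m$. So $\mathcal F$ itself has a subsheaf $\mathcal E$ of slope at least $l\mu H^m-C$.

Apply Lemma~\ref{pos} to $\mathcal E$, and put
\[
A^\circ=A-\tfrac1{l\rho}R,\qquad G=D+tA^\circ+(m+2)H .
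\]
Then $A^\circ$ has bounded denominators, and $A^\circ|_{X_S}\preceq CN_S$ for general $S$.

Fix a rational $\lambda\ge0$. Let $P$ be $1/k$ times the free part of $|k(G+D+\lambda H)|$ on a resolution, with $k$ sufficiently divisible. Lemma~\ref{pos}(2) gives $P^nH^m\ge(t/l_0)^n$. Restriction to a general $X_S$ gives $P^{n+1}H^{m-1}\le C(\lambda)$. The sequence $P^jH^{d-j}$ is log-concave, so $P^d\le C(\lambda)$. Letting $k\to\infty$, we obtain
\begin{equation}\label{upper}
\vol(G+D+\lambda H)\le C(\lambda).
\end{equation}

\step{Step 3: removing $D$.}
Let $N$ be $1/k$ times the free part of $|kG|$ on a resolution $p:W\to X$. On the generic fiber, $N-D\sim_\Q tA$. By \eqref{upper}, the number $D(N+H)^{d-1}$ is bounded. Lemma~\ref{morse} therefore gives a bounded integer $\lambda$ such that $P_0=A^\circ+\lambda H$ has volume at least $1$. By \eqref{upper} and Lemma~\ref{std}(3),
\[
p_*N+D+H\preceq CP_0 .
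\]
Since $K_X\preceq D$, the remark and Lemma~\ref{std}(4) show that a bounded multiple of $P_0$ is a Weil divisor with birational linear system. Let $L$ be a member of it. The volume bounds follow from \eqref{upper} and from the bound $v$.
\end{proof}

\subsection{Controlling vertical divisors}
It remains to prove the following criterion, which puts no bound on $V$.

\begin{thm}\label{crit}
Fix $d,c,\eps$. Let $(X,B)$ be $\eps$-lc of dimension $d$, let $f:X\to Z$ be a fibration, and let $H$ be very ample on $Z$. Let $L\ge0$ and $V$ be Weil divisors on $X$. Assume that
\begin{itemize}
\item $D-H$ is nef,
\item $|L|$ is birational, $\vol(D+L)\le c$ and $\vol((D+L)|_F)\le c$, and
\item $V$ is vertical, and $L+V$ is $\Q$-Cartier and nef over $Z$.
\end{itemize}
Then $X$ has a very ample divisor $H_X$ with $(H_X+D)\cdot H_X^{d-1}\le C$.
\end{thm}

It suffices to take a sequence of such data and find a bound valid for almost all its members. We omit the index $i$. From now on, constants are independent of $i$, and statements are meant for almost all $i$.

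Move the vertical fixed part of $|L|$ into $V$, and replace $L$ by a general member of its linear system. The vertical coefficients of $L$ are then at most $1$. Let $X'\to X$ be a small $\Q$-factorialization. Take $\pi:Y\dashrightarrow X'$ and $\Sigma$ from Proposition~\ref{contr}; the same $Y$ serves for all choices of $X'$. Since $H\preceq D\preceq CL$, the system $|H|$ has bounded degree on $Y$. After a bounded blow-up, we have a bounded morphism $g:Y\to Z$ that factors through a bounded resolution $Z'$ of $Z$. Write $a(u)=a(u,X,B)$.

\begin{lem}\label{lct}
For every effective $\R$-divisor $G\preceq L$ on $X'$ and every valuation $u$, we have $u(G)\le Ca(u)$. The constant does not depend on the choice of $X'$.
\end{lem}
\begin{proof}
Such a $G$ is dominated by an effective $\Q$-divisor $\Q$-linearly equivalent to $2L$. By Proposition~\ref{contr}(3), it is enough to show $u(L)\le Ca(u)$.

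\step{Step 1: reduction to a finite-dimensional space.}
On the general fiber $L$ is nef. Apply Proposition~\ref{contr}(4) there, and Proposition~\ref{contr}(2) on $X'$. This gives $\ord_E(L)\le C$ for every horizontal prime divisor $E$ on $Y$.

Fix $u$. Since $L+V$ is nef and big over $Z$, after adding a multiple of $H$ to $V$ we can find
\[
G=L+V+\tfrac1q\Div s\ge0\quad\text{on }X',\qquad u(G)\le a(u).
\]
Choose a vertical Weil divisor $V_Y$ with $\pi_*V_Y=V$ and with large coefficients along the vertical exceptional divisors. By the bound on horizontal divisors,
\[
G_Y:=\tfrac1q\Div_Ys+C\Sigma+V_Y\ge0
\]
for an integer $C$. Fix $0\le T_0\sim K_Y+(d+1)H_Y$ and put $T=T_0+C\Sigma$. This bounded divisor does not depend on $u$. By Lemma~\ref{std}(2), there is a nonzero rational function $s'$ with
\[
\Div s'+T+V_Y\ge0,\qquad u(\Div s'+T+V_Y)\le u(G_Y).
\]
In particular $u(s')\le u(s)/q$, and $s'\in H^0(Y_\eta,T)$.

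\step{Step 2: expansion in a basis.}
Make the following choices over $\K$, so that they are bounded. Choose a basis $s_1,\dots,s_\rho$ of $H^0(Y_\eta,T)$ over $\C(Z)$. Choose $H_0\in|CH|$ so that $U=Z\setminus H_0$ is smooth, $g$ is smooth over $U$, and the $s_j$ form a basis of $g_*\cO_Y(T)|_U$. Choose a transcendence basis of $\C(Y)$ over $\C(Z)$.

The field $\C(Z)$ is algebraically closed in $\C(Y)$, so some generalized Wronskian of the $s_j$ in the corresponding derivations is nonzero. By Cramer's rule, the coefficients in
\[
s'=\sum\varphi_js_j,\qquad\varphi_j\in\C(Z),
\]
are obtained from $s'$ by differential operators of bounded order whose coefficients have bounded degree. Hence $\ord_E\varphi_j\ge\ord_Es'-C$ for every prime divisor $E$ on $Y$.

Over $U$, the divisor $V_Y$ is a pullback, so the projection formula gives $\Div\varphi_j+V_Y\ge0$ there. Together these estimates give $\Div\varphi_j+V_Y+CH_0\ge0$ on $Y$, whenever $\varphi_j\neq0$. Pushing forward, $\Div\varphi_j+V+CH_0\ge0$ on $X'$.

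\step{Step 3: evaluation at $u$.}
By Lemma~\ref{std}(1) and Proposition~\ref{contr}(2), both $u(H_0)$ and $|u(s_j)|$ are at most $Ca(u)$. Therefore
\[
u(s)/q\ge u(s')\ge\min_j u(\varphi_js_j)\ge-u(V)-Ca(u).
\]
It follows that $u(L)=u(G)-u(V)-u(s)/q\le Ca(u)$.
\end{proof}

In particular, Lemma~\ref{std}(5) applies to $X'$. Through the surjection $\pi_*:N^1(Y)_\R\to N^1(X')_\R$, we regard curve classes of $X'$ as elements of $N_1(Y)_\R$. We use the notation $\|\cdot\|$, $\Lambda$, $\pr$ of Section~\ref{seq} for $Y$, and we omit $\pi_*$.

\begin{lem}\label{integral}
There is a fixed integer $I>0$ such that every curve $\gamma\subset X'$ is represented on $Y$ by a rational $1$-cycle with homology class in $\frac1IH_2(Y,\Z)$. Consequently Lemma~\ref{classes}(1) applies to curves of bounded norm on $X'$, and every curve has norm at least $1/C$.
\end{lem}
\begin{proof}
Let $p:W\to X'$ and $q:W\to Y$ be a common resolution, and let $E_k$ be the $p$-exceptional divisors. By the negativity lemma, there is a rational $1$-cycle $\gamma_W$ with $p_*\gamma_W=\gamma$ and $E_k\cdot\gamma_W=0$ for all $k$. Then $q_*\gamma_W$ represents $\gamma$.

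Let $x\in H^2(Y,\Z)$. Since $X'$ is $\Q$-factorial with rational singularities, \cite[12.1.4]{KM} gives
\[
q^*x=p^*y+\sum b_k[E_k],\qquad y\in H^2(X',\Q).
\]
Thus $x\cdot q_*\gamma_W=y\cdot\gamma$. The restriction of $y$ to the smooth locus $j:X^\circ\hookrightarrow X'$ is the image of an integral class $z$, because $H^2(X^\circ,\Z)$ is unchanged by removing a subset of codimension two.

By Lemma~\ref{std}(5), $R^1j_*\Z=0$, and a fixed integer $I$ kills the torsion in every stalk of $R^2j_*\Z$. The germs of $z$ are torsion. The exact sequence
\[
0\to H^2(X',\Z)\to H^2(X^\circ,\Z)\to H^0(X',R^2j_*\Z)
\]
shows that $Iy$ is integral. This proves the first claim. By Lemma~\ref{classes}(1), a curve of norm at most $1$ restricts to a nonzero element of a fixed finite set of linear forms on $\Lambda$. This gives the lower bound.
\end{proof}

\begin{prop}\label{real}
There is a class $N\in N^1(X')_\R$, numerically trivial over $X$, such that $L\preceq N\preceq CL$ and
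\[
N\cdot\gamma\ge\|\gamma\|
\]
whenever $\gamma$ spans an extremal ray of $\overline{NE}(X')$ that is not contracted to $X$.
\end{prop}
\begin{proof}
Let $\Lambda^v\subset\Lambda$ be spanned by the vertical prime divisors of $Y_\infty\to Z_\infty$.

\step{Step 1: inequalities on extremal rays.}
Choose a generator $\gamma$ of each extremal ray as follows. If the ray is negative for some klt pair on $X'$, take a curve of least degree in it, and set $e(\gamma)=\max\{D\cdot\gamma,1\}$. Otherwise take any generator, and set $e(\gamma)=D\cdot\gamma$. In both cases
\[
(K_{X'}+\Theta)\cdot\gamma\ge-2d\,e(\gamma)\qquad\text{for every klt pair }(X',\Theta).
\]

Let $\|x\|\le1$. For a suitable constant $C_0$, the class $C_0L+x$ is represented by an effective divisor $G\preceq CL$. If $x\in\Lambda^v$, so is $C_0H+x$. By Lemma~\ref{lct}, $(X',B+\theta G)$ is klt for a fixed $\theta>0$. Since $H\cdot\gamma\le D\cdot\gamma$, we obtain
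\begin{equation}\label{rays}
\|\gamma\|\le C_0\,L\cdot\gamma+C_1e(\gamma),\qquad|x\cdot\gamma|\le C_1\|x\|\,e(\gamma)\quad(x\in\Lambda^v).
\end{equation}
Call $\gamma$ \emph{critical} if $e(\gamma)\ne D\cdot\gamma$. Then $\gamma$ is a curve and $e(\gamma)=1$. It is contracted to $Z$, because $H\cdot\gamma<1$. By \eqref{rays} and Lemma~\ref{integral}, critical curves satisfy $L\cdot\gamma\ge-C_1/C_0$, and their restrictions to $\Lambda^v$ lie in a fixed finite set.

All this holds uniformly on the small $\Q$-factorializations of $X$, whose spaces $N^1$ we identify. Let $\mathcal R$ be the set of critical curves, on any of them, that are contracted to $X$ and have $L\cdot\gamma\le0$. These have bounded norm. They span $N_1(X'/X)$: an extremal ray of $\overline{NE}(X'/X)$ on which $L$ is positive can be flipped over $X$, and the flip replaces it by the opposite ray.

\step{Step 2: a bounded substitute for $V$.}
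Let $V_Y$ be the strict transform of $V$. It is the sum of a pullback from $Z'$ and a combination of the components of a bounded vertical divisor. By Lemma~\ref{classes}(1) on $Z'$ and the projection formula, pullback maps the kernel of $\pr$ for $Z'$ into the kernel of $\pr$ for $Y$. Hence $\pr(V_Y)\in\Lambda^v$.

For fixed $k>0$, consider the following system in the unknown $x\in\Lambda^v$:
\[
(L+x)\cdot\gamma=0\quad(\gamma\in\mathcal R),\qquad(L+x)\cdot\gamma\ge0\quad(\gamma\subset X'\text{ critical},\ L\cdot\gamma\le k).
\]
The curves involved have bounded norm, so they are orthogonal to $\ker\pr$. Since $L+V$ comes from $X$ and is nef over $Z$, the class $x=\pr(V_Y)$ is a solution.

Hoffman's lemma \cite{Hof} says that a solvable system $\ell_j(x)\ge b_j$, with the $\ell_j$ taken from a fixed finite set, has a solution of norm at most $C\max_j\{b_j,0\}$. So our system has a solution with $\|x\|\le C_2$, where $C_2$ is independent of $k$. Take $k>C_1C_2$. Then \eqref{rays} shows that $(L+x)\cdot\gamma\ge0$ for all critical curves on $X'$.

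Put $N_0=L+x+\lambda D$, with $\lambda$ a large constant. Then $N_0\succeq L$, and $N_0$ is trivial over $X$. By \eqref{rays}, $N_0\cdot\gamma\ge\|\gamma\|/C_0$ on non-critical rays, and
\[
N_0\cdot\gamma\ge\max\{0,\|\gamma\|/C_0-C\}
\]
on critical ones. So $N_0$ is nef, and $N_0\cdot\gamma\ge\|\gamma\|/(2C_0)$ except for critical curves of bounded norm.

\step{Step 3: the remaining rays.}
We look for $y\in\Lambda$ that vanishes on $\mathcal R$ and is at least $1$ on those of the excepted curves that are not contracted to $X$. A solution is the projection of any class that represents an ample Cartier divisor of $X$. By Lemma~\ref{classes}(1), only finitely many such systems occur, so there is a solution of bounded norm. A bounded multiple of $y+\lambda'N_0$, with $\lambda'$ a large constant, is the required $N$.
\end{proof}

\subsection{Bounded models and conclusion}
\begin{proof}[Proof of Theorem~\ref{crit}]
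Choose $X'$ so that $-K_{X'}$ is nef over $X$. This is possible by running an MMP over $X$ for $K+(1+\theta)B$, with $\theta>0$ small.

\step{Step 1: a bounded resolution of $X'$.}
Apply Proposition~\ref{real} with $X'$ in place of $X$. Together with Lemma~\ref{integral}, it gives an ample $\Q$-divisor $N'\preceq CL$ that has degree at least $1$ on every curve of $X'$.

Let $Y'$ be a $\Q$-factorial terminal minimal model over the graph of $\pi$, with morphisms $\sigma:Y'\to Y$ and $p':Y'\to X'$. By the cone theorem,
\[
D':=K_{Y'}+2d(\sigma^*H_Y+p'^*N')
\]
is nef. It is $\Q$-linearly equivalent to $K_{Y'}+B'$ for a $\frac12$-lc pair $(Y',B')$. Pushing forward to $X'$ bounds $\vol(D'+\sigma^*H_Y)$. Thus $(Y',B')$ and $\sigma^*H_Y$ satisfy the hypotheses of Theorem~\ref{crit} over a point.

Let $N''$ be the class given by Proposition~\ref{real} for these data. We may choose the bounded model used there to have a bounded morphism to $Y$. So the $\sigma$-exceptional divisors $E_j$ are bounded in number and in norm. By Lemma~\ref{std}(1), $kH_Y-\sigma_*N''$ is nef for a bounded integer $k$. Hence
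\[
N''+\sigma^*(kH_Y-\sigma_*N'')=k\sigma^*H_Y-\sum b_jE_j,\qquad b_j\ge0,
\]
is ample, and it remains so when the $b_j$ are rounded down to multiples of $1/q$, for a fixed large $q$.

Cartier indices on $Y'$ are bounded, by Lemmas~\ref{lct} and~\ref{std}(5). We obtain an ample Cartier divisor $G\preceq C\sigma^*H_Y$. By \cite[Theorem 1.1, Lemma 1.2]{Kol}, a bounded multiple of $K_{Y'}+(2d+1)G$ is very ample. It is $\preceq C\sigma^*H_Y$, so $Y'$ and $\sigma$ are bounded.

Resolving $Y'$ together with $\Sigma$ and the $E_j$, we get a bounded smooth $W$ and a morphism $p:W\to X'$. Its reduced exceptional divisor $\Sigma_W$ is bounded and has simple normal crossings, and $p_*H_W\preceq CL$.

\step{Step 2: $X$ as an ample model.}
Take $N$ from Proposition~\ref{real} for $X'\to X$. Since $\|K_Y\|$ is bounded, the class $M=-K_{X'}+\lambda N$ is nef for a large constant $\lambda$, and $L\preceq M\preceq CL$. The nef classes $p^*M$ and $p^*N$ have bounded degree, because their sums with $H_W$ have bounded volume. They are $\succeq H_W/C$, because $H_W\preceq p^*p_*H_W$.

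Put $\Delta=(1-\eps')\Sigma_W$, for a fixed rational $\eps'\in(0,\eps)$. Then
\[
K_W+\Delta+p^*M\equiv\lambda p^*N+E,
\]
with $E\ge0$ exceptional over $X'$. The ample model of this divisor is $X$. By Lemma~\ref{models}, $X$ and $W\to X$ are bounded. So $X$ has a very ample divisor $H_X$ whose pullback is $\preceq CH_W$. Then $H_X+D\preceq CL$, which bounds $(H_X+D)^d$ and proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $t_0$ be the least of the numbers given by Lemma~\ref{fiber} for $(n,v+1,\eps/2)$ with $1\leq n\le d$.

Let $A_0$ be a small ample $\R$-divisor on $X$. On a resolution, $\mathbf M+A_0$ is nef and big. Hence $D+A_0\sim_\R K_X+B_1$ for an ordinary $\frac{2\eps}3$-lc pair $(X,B_1)$. Perturb $B_1$ to a rational boundary, keeping $K_X+B_1$ $\Q$-Cartier, ample over $Z$ and $\succeq D$. Then add a general $\Q$-divisor with small coefficients that is equivalent to $(2d+2)H$.

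We obtain an $\frac\eps2$-lc $\Q$-pair $(X,B_2)$. By the cone theorem, $D_2=K_X+B_2$ has $D_2-H$ ample. If the perturbations are small, then $\vol((D_2+A)|_F)\le v+1$, and the new height at $t$ is at most
\[
r+1+(n+1)(2d+2)r(v+1).
\]
Proposition~\ref{system} and Theorem~\ref{crit} give a very ample $H_X$ with $(H_X+D_2)\cdot H_X^{d-1}\le C$. We have $H\preceq D_2$ and $B+\mathbf M_X\preceq D_2-K_X$. Finally, adjunction on a curve section gives $-K_X\cdot H_X^{d-1}\le2+(d-1)H_X^d$.
\end{proof}

\subsection{Necessity of the hypotheses}\label{examples}
Consider the Hirzebruch surfaces $\mathbb F_k\to\mathbb P^1$ with $A=-K_{\mathbb F_k/\mathbb P^1}$. They carry klt boundaries with $D\sim_\Q0$, so ``$\eps$-lc'' cannot be weakened to ``klt''. With $B=\mathbf M=0$ they are smooth of height $8(1-t)$, so relative nefness of $D$ cannot be dropped. The next example concerns the choice of height.

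\begin{exmp}
Let $E\subset\mathbb F_1$ be the negative section and $P$ the class of a ruling. Let $X_k$ be the blow-up of $\mathbb F_1\times\mathbb P^1$ along $E\times\{k\text{ points}\}$, with $k\ge2$. Fiber it over $Z=\mathbb P^1$, and let $H$ be a point. Put $A=-K_{X_k/Z}$. Then $A+kH$ is free, because $-K_{\mathbb F_1}$ and $-K_{\mathbb F_1}-E$ are free. A general $B\sim_\Q A+kH+48P$ gives a $\frac12$-lc pair with $D\sim_\Q48P+(k-2)H$ nef. We have
\[
A^3=-4k,\qquad A^2H=8,\qquad PA^2=-k,\qquad PAH=2.
\]
Hence $\bar A=A+\frac k6H$, and
\[
h_f(t)=24kt(24-t)-48t(24+t),\qquad D\cdot\bar A^2=-8k-16 .
\]
The $X_k$ have Picard number $k+3$, so they are unbounded. With the polarization $qA$, the fiber volume is independent of $k$, and the height is negative for all $t\ge24/q$. Thus $t_0$ must tend to $0$ as $v\to\infty$. Nor can the height be replaced by $D\cdot\bar A^n\cdot H^{m-1}$, the only term of $h_f$ that survives in the Calabi--Yau case.
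\end{exmp}

\appendix
\section{An Izumi inequality for pluricanonical forms}\label{app}
Let $\omega\ne0$ be a rational $q$-canonical form on a variety. Put $a_\omega(\ord_E)=1+\frac1q\ord_E\omega$, and extend by homogeneity. This is the log discrepancy function of the sub-pair with boundary $-\frac1q\Div\omega$. By the Hurwitz formula, it is unchanged under finite extension of the function field. We call $\omega$ \emph{$\eps$-lc} if $a_\omega(\ord_E)\ge\eps$ for every prime divisor $E$ on every model.

\begin{thm}\label{izumi}
Fix $d,c,\eps$. Let $Y$ be smooth of dimension $d$ with $H_Y^d\le c$. Let $\omega$ be an $\eps$-lc $q$-canonical form whose poles on $Y$ have degree at most $cq$. Then $a(u,Y)\le Ca_\omega(u)$ for every valuation $u$.
\end{thm}

For effective boundaries, estimates of this kind are due to Birkar \cite{BirB,BirS}. The version for sub-pairs is closely tied to the boundedness of minimal modifications \cite{Jiao}, and we claim no priority for it. We give a direct proof of the form we need. Like the toric argument in \cite{BC}, it is an induction on the relative dimension.

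Let $K=K'(y)$, where $K'$ is a function field over $\C$ with a nonzero top form $\omega_0$. Let $\omega=(P/Q)(\omega_0\wedge dy)^q$ be $\eps$-lc, with $P,Q\in K'[y]$ of degree at most $cq$. Extend a valuation $u$ of $K'$ to $\overline{K'}$. For $z\in\overline{K'}$ and $\theta\in\Q$, put
\[
u_{z,\theta}\Bigl(\sum c_j(y-z)^j\Bigr)=\min_j\,(u(c_j)+j\theta).
\]
This depends only on the disc $\{z':u(z'-z)\ge\theta\}$. The restrictions of the $u_{z,\theta}$ to $K$ are exactly the divisorial extensions of $u$, and
\[
a_\omega(u_{z,\theta})=a_{\omega_0}(u)+\theta+\tfrac1q\,u_{z,\theta}(P/Q).
\]
Call a disc \emph{heavy} if it contains at least $q$ roots of $Q$, counted with multiplicity.

\begin{lem}\label{disc}
The function $(z,\theta)\mapsto a_\omega(u_{z,\theta})$ attains its minimum, and every minimizing disc is heavy. If $u=\ord_{E}$ for a prime divisor $E$, then the minimum is at least a constant $\delta_1(c,\eps)>0$.
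\end{lem}
\begin{proof}
As a function of $\theta$, it is positive, piecewise linear and $(1+c)$-Lipschitz. Its left derivative is $1+(n_P-n_Q)/q$, where $n_P,n_Q$ count the roots in the disc. So a disc that is not heavy can be enlarged to a heavy one with smaller value. Heavy discs can be centered at the finitely many roots of $Q$. This proves the first claim.

Let $u=\ord_E$, and let $K^h$ be the henselization of $K'$. The conjugates of a heavy disc over $K^h$ are disjoint and heavy, so there are at most $c$ of them. The mean $z$ of the roots of $Q$ in the disc lies in the disc, and it has degree at most $c$ over $K^h$. Hence the value group of $u_{z,p/s}$ on $K$ contains $\Z$ with index at most $cs$. This gives $a_\omega(u_{z,p/s})\ge\eps/(cs)$.

Put $N=\lceil2c(1+c)/\eps\rceil$. By Dirichlet's theorem, choose $1\le s\le N$ and $p$ with $|s\theta-p|\le1/N$. Then
\[
a_\omega(u_{z,\theta})\ge\frac1s\Bigl(\frac\eps c-\frac{1+c}N\Bigr)\ge\frac\eps{2cN}.\qedhere
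\]
\end{proof}

\begin{lem}\label{elim}
Given $n,c,\eps$, there is $\delta>0$ with the following property. Let $P,Q\in\C(x_0)[x_1,\dots,x_n]$ have degree at most $cq$, and suppose that $\omega=(P/Q)(dx_0\wedge\dots\wedge dx_n)^q$ is $\eps$-lc. Then $a_\omega(w)\ge\delta\,w(x_0)$ for every valuation $w$.
\end{lem}
\begin{proof}
We may assume $w(x_0)=1$. For $n=0$ take $\delta=\eps$. Otherwise put $y=x_n$, $K'=\C(x_0,\dots,x_{n-1})$, $\omega_0=dx_0\wedge\dots\wedge dx_{n-1}$ and $w'=w|_{K'}$. We may assume that $w=w'_{z,\theta}$ minimizes $a_\omega$ among the extensions of $w'$.

Let $z_1,\dots,z_N$ be the roots of $Q$ in $y$, with multiplicity. Let $k$ be the number of indices $j$ for which $w'_{z_j,\theta}$ is also a minimizer. By Lemma~\ref{disc}, $k\ge q$. With a new variable $\xi$, let $\sigma\in K'(\xi)$ be the $k$-th elementary symmetric function of the elements $(P/Q)(z_j+\xi)$. It is the quotient of the coefficients of $T^k$ and $T^0$ in
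\[
\operatorname{Res}_y\bigl(Q(y),\,Q(y+\xi)+TP(y+\xi)\bigr).
\]
So $\sigma=\sum P_j\xi^j/\sum Q_j\xi^j$, where $P_j,Q_j$ have degree at most $2c^2q^2$ in $x_1,\dots,x_{n-1}$.

Extend each valuation $u$ of $K'$ monomially, giving $\xi$ the weight $\theta u(x_0)$, and set
\[
b(u)=a_{\omega_0}(u)+\theta u(x_0)+\tfrac1{qk}\,u(\sigma).
\]
Then $b(u)\ge\min_ja_\omega(u_{z_j,\theta u(x_0)})$. By Lemma~\ref{disc}, $b(\ord_E)\ge\delta_1$ for every prime divisor $E$. At $w'$, exactly one term of the symmetric function has least value. Hence $\sigma\neq0$ and $b(w')=a_\omega(w)$.

Choose an integer $e\ge2$ with $e\theta\in\Z$. Let $P'$ and $Q'$ be general linear combinations of the $P_j^ex_0^{je\theta}$ and of the $Q_j^ex_0^{je\theta}$, respectively. Put
\[
\omega'=x_0^{eqk\theta}\,(P'/Q')\,\omega_0^{eqk}.
\]
On a model that resolves both linear systems and extracts $w'$, the function $b$ is the log discrepancy function of a log smooth sub-pair. The sub-pair of $\omega'$ is obtained from it by adding general members of two free systems, with coefficients $\pm1/(eqk)$. So $\omega'$ is $\min\{\delta_1,\frac12\}$-lc, and $a_{\omega'}(w')=b(w')$. Since $k\ge q$, the degrees of $P'$ and $Q'$ are at most $2c^2\cdot eqk$. We conclude by induction on $n$.
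\end{proof}

\begin{proof}[Proof of Theorem~\ref{izumi}]
\emph{Step 1: functions of bounded degree.}
Let $x_0$ be a nonconstant rational function whose poles have degree at most $j$. We claim that $u(x_0)\le C(j)\,a_\omega(u)$.

Choose quotients $x_1,\dots,x_{d-1}$ of general sections of $H_Y$, with a common denominator. Then $\C(Y)$ has degree $\nu\le j$ over $K_0=\C(x_0,\dots,x_{d-1})$. Write $\omega=\varphi\,(dx_0\wedge\dots\wedge dx_{d-1})^q$. The poles of $\varphi$ have degree at most $C(j)q$. By Lemma~\ref{std}(1), $\varphi$ is a quotient of two sections of $C(j)qH_Y$.

Extend $u$ to a Galois closure over $K_0$. Let $k$ be the number of the $\nu$ conjugates of $\varphi$ that have least value, and let $\varphi_0\in K_0$ be the $k$-th elementary symmetric function of all the conjugates. As in the previous proof, the form
\[
\omega'=\varphi_0\,(dx_0\wedge\dots\wedge dx_{d-1})^{qk}
\]
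is $\frac\eps\nu$-lc and satisfies $a_{\omega'}(u|_{K_0})\le a_\omega(u)$.

For $d\geq2$, take a general line in a general hyperplane $\{x_0=\text{const}\}$. Its preimage is a curve of degree at most $j$ in $Y$. So $\varphi$ has at most $C(j)q$ poles on that curve, and hence so does $\varphi_0$ on the line. This bounds the degree of $\varphi_0$ in $x_1,\dots,x_{d-1}$ by $C(j)q$. The claim follows from Lemma~\ref{elim}.

\step{Step 2: arbitrary divisors.}
Let $\tau=\sup\{u(G):0\le G\sim_\Q H_Y\}$, which is finite. By Lemma~\ref{std}(1), $u(G)\le\tau\deg G$ for every $G\geq0$. Hence
\[
a(u,Y)\le a_\omega(u)+c\tau .
\]
Let $k=\lceil c\rceil+1$ and $0\le G\sim_\Q H_Y$. By Lemma~\ref{std}(2), the free system $|K_Y+(k+d+1)H_Y|$ has a member of value at least $k\,u(G)-a(u,Y)$. It also has a member of value $0$. Apply Step 1 to the quotient of the two sections, and take the supremum over $G$. This gives
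\[
k\tau\le Ca_\omega(u)+a(u,Y)\le(C+1)a_\omega(u)+c\tau .
\]
Thus $\tau\le Ca_\omega(u)$, and the theorem follows.
\end{proof}

\end{document}
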